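\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[Turing instability and blowup]{Turing instability leads to blowup in the Gierer--Meinhardt system and in its shadow limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
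We study the Gierer--Meinhardt system
\[
\partial_t u=\e^2\Delta u-u+\frac{u^p}{v^q},\qquad \tau\partial_t v=D\Delta v-v+\frac{u^r}{v^s}
\]
and its shadow limits, with Neumann conditions on a smooth bounded domain of $\R^N$. We prove that small random perturbations of the homogeneous state $(1,1)$ blow up in finite time, with probability tending to one as $\e\to0$. This holds when $\frac r{p-1}<1$ for the full system, when $\frac r{p-1}<\frac N2+1$ for the shadow system, and when $\frac r{p-1}<\frac N2$ for the nonlocal equation. The first two thresholds are sharp. The inhibitor stays bounded, the blowup set is finite, and at each blowup point $a$
\[
u(x,t)\sim v(a,T)^{\frac q{p-1}}\Big[(p-1)(T-t)+\frac{(p-1)^2}{4p}\frac{|x-a|^2}{\e^2|\ln(T-t+|x-a|^2)|}\Big]^{-\frac1{p-1}}.
\]
If $N\ge3$, all these points lie on the boundary. For fixed small $\e$ we show that arbitrarily small perturbations blow up. In a smaller range of parameters, and in a class of domains containing the balls, all small perturbations in a generic direction blow up, at a single point near a hot spot.
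\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Turing \cite{Tur52} observed that an equilibrium which is stable for a chemical reaction may lose its stability when the reactants diffuse at different rates. He proposed that biological patterns grow in this way out of small random disturbances. The best known model built on this idea is that of Gierer and Meinhardt \cite{GM72}. In a smooth bounded domain $\Omega\subset\R^N$, $N\geq1$, an activator $u>0$ solves
\begin{equation}\label{act}
\partial_t u=\e^2\Delta u-u+\frac{u^p}{v^q}\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega,
\end{equation}
and an inhibitor $v>0$ solves
\begin{equation}\tag{GM}\label{GM}
\tau\partial_t v=D\Delta v-v+\frac{u^r}{v^s}\ \text{ in }\Omega,\qquad \partial_\nu v=0\ \text{ on }\partial\Omega .
\end{equation}
Here $p>1$, $s>-1$ and $q,r,\tau,D>0$. Write $\av f$ for the mean of $f$ over $\Omega$. As $D\to\infty$ the inhibitor becomes independent of $x$, and \eqref{GM} is replaced by the shadow equation \cite{Kee78}
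\begin{equation}\tag{S}\label{S}
\tau v'=-v+\av{u^r}v^{-s}.
\end{equation}
If moreover $\tau=0$, then
\begin{equation}\tag{NL}\label{NL}
v=\av{u^r}^{\frac1{s+1}},
\end{equation}
and \eqref{act} becomes the nonlocal equation $\partial_tu=\e^2\Delta u-u+u^p\av{u^r}^{-\gamma}$ with $\gamma=\frac q{s+1}$. We name the three models after their second equations.

The state $(u,v)=(1,1)$ is stable under spatially constant perturbations when
\begin{equation}\label{turing}
p-r\gamma<1,\qquad \tau(p-1)<s+1 .
\end{equation}
For small $\e$ it is unstable under nonconstant ones. This is the Turing instability.

Whether solutions can blow up depends on
\[
\rho=\frac r{p-1}.
\]
Suppose that $p-r\gamma<1$ and $s\ge0$. All solutions of \eqref{GM} are global if $\rho>1$, by Li, Chen and Qin \cite{LCQ95} and Jiang \cite{Jia06}. Some blow up if $\rho<1$; see \cite{LCQ95,NST06,Zou15,LPS17}, and \cite{SS26} for recent work on the case $p-r\gamma=1$. All solutions of \eqref{S} are global if $\rho>\frac N2+1$, by Li and Ni \cite{LN09}, and Li and Yip \cite{LY14} showed that this exponent is optimal. For \eqref{NL}, Kavallaris and Suzuki \cite{KS17} found radial blowup solutions and interpreted them as a form of Turing instability. Duong, Kavallaris and Zaag \cite{DKZ21} then constructed, for $\rho<\frac N2$ and $r\gamma\ne p-1$, a stable solution which blows up at one interior point with the logarithmic profile of \cite{BK94,MZ97b}. A construction for $\rho=\frac N2$ and small $\gamma$ is given in \cite{DGKZ22}.

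These blowup solutions start far from $(1,1)$, typically from a tall and carefully shaped spike. So they leave open the question behind the interpretation of \cite{KS17,DKZ21}: \emph{does the Turing instability of the homogeneous state itself end in blowup, and if so, where and with which pattern?} Guo and Hwang \cite{GH07} follow a Turing instability only while the perturbation is small. Unbounded growth has been derived from such an instability in \cite{MHKS18}, and blowup in \cite{KSZ16}, but there the activator does not diffuse. We know of no earlier answer for $\e>0$.

The purpose of this paper is to answer the question for all three models. Typical small noise leads to blowup, with the pattern found in \cite{DKZ21}. For \eqref{GM} and \eqref{S} this happens in the whole range of $\rho$ in which blowup is possible, apart from the endpoint. In dimension $N\ge3$ the blowup takes place on the boundary.

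Several results on the scalar equation $\partial_tu=\e^2\Delta u+u^p$ are related to ours. For small diffusion, blowup occurs near the maxima of the data \cite{Yag04,FI10}. For large diffusion, it occurs near hot spots \cite{IM03,IY05}. On the line, Dejak, Gang, Sigal and Wang \cite{DGSW08} obtained the logarithmic profile for data close to an explicit slowly varying family, by following the curvature at the maximum. We use that idea too. Since our data are not at our disposal, we combine it with approximation by polynomials at geometric scales, in the manner of Caffarelli \cite{Caf89}. The region around the core is compared with an ODE, as in Merle and Zaag \cite{MZ97a}. The description of the early stage by a smoothed Gaussian field followed by an ODE flow appears, for the Allen--Cahn equation, in Hairer, L\^e and Rosati \cite{HLR23}.

\section{Main results}

The domain and $p,q,r,s,\tau$ are fixed throughout. So is $D$, except in Theorem \ref{thm-hot}. For \eqref{NL} we put $\tau=0$, and the datum $v_0$ is to be ignored. Set
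\[
\rho_*=1\ \text{ for \eqref{GM}},\qquad \rho_*=\tfrac N2+1\ \text{ for \eqref{S}},\qquad \rho_*=\tfrac N2\ \text{ for \eqref{NL}}.
\]
Initial data belong to $X=\{f\in C^{2,3/4}(\bar\Omega):\partial_\nu f=0\}$.

\begin{definition}
A solution \emph{blows up regularly} if its maximal existence time $T$ is finite, $v$ has a positive continuous extension up to $t=T$, the set of blowup points of $u$ in $\bar\Omega$ is finite and nonempty, and at each blowup point $a$
\begin{equation}\label{profile}
u(x,t)\sim(\theta^*)^{-\frac1{p-1}}\Big[(p-1)(T-t)+\frac{(p-1)^2}{4p}\frac{|x-a|^2}{\e^2|\ln(T-t+|x-a|^2)|}\Big]^{-\frac1{p-1}}
\end{equation}
as $(x,t)\to(a,T)$ in $\bar\Omega\times[0,T)$, where $\theta^*=v(a,T)^{-q}$.
\end{definition}

Formula \eqref{profile} is a space-time profile in the spirit of \cite{Sou19}. It contains the Type I rate, the intermediate profile and the final profile
\[
u(x,T)\sim(\theta^*)^{-\frac1{p-1}}\Big[\frac{(p-1)^2}{8p}\frac{|x-a|^2}{\e^2|\ln|x-a||}\Big]^{-\frac1{p-1}}\quad\text{as }x\to a .
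\]

Let $\xi$ be Gaussian white noise on $\Omega$, and let $e^{t\Delta}$ be the Neumann heat semigroup. The smooth random field
\[
g_\e=\e^{N/2}e^{\e^2\Delta}\xi
\]
has variance of order one, and its correlation length is the diffusion length $\e$ of the activator. Put $N_*=\max(N,2N-2)$.

\begin{theorem}[Small noise leads to blowup]\label{thm-noise}
Consider any of the three models with $\rho<\rho_*$. Let $k>0$, $u_0=1+\e^kg_\e$ and $v_0=1$. The following hold with probability tending to one as $\e\to0$.
\begin{itemize}
\item[$(i)$] The solution blows up regularly.
\item[$(ii)$] The blowup time is $T=t_\e+o(1)$, where
\[
(p-1)t_\e=k|\ln\e|+\frac{N-2}4\ln|\ln\e|+\frac N4\ln\frac{8\pi k}{p-1}-\ln\big((p-1)\sqrt{2N_*}\big).
\]
\item[$(iii)$] If $N\ge3$, all blowup points lie on $\partial\Omega$. If $N=1$, they all lie in $\Omega$.
\end{itemize}
\end{theorem}

Next we fix $\e$ and let the size of the perturbation tend to zero.

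\begin{theorem}[Instability by blowup]\label{thm-fixed}
Consider any of the three models with $\rho<\rho_*$. Let $x_0\in\Omega$ and $\varrho>0$. For every sufficiently small $\e$, each neighborhood of $(1,1)$ contains a nonempty open set of data whose solutions blow up regularly at exactly one point. This point lies within distance $\varrho$ of $x_0$.
\end{theorem}

\begin{corollary}[Classical exponents]
Theorems \ref{thm-noise} and \ref{thm-fixed} apply to the shadow system \eqref{S} with $(p,q,r,s)=(2,1,2,0)$ in every smooth bounded domain of $\R^3$, for every $\tau>0$.
\end{corollary}

Indeed, $\rho=2<\frac52$ in this case.

Let $\mu_1$ be the first positive Neumann eigenvalue of $-\Delta$, and let $P_1$ be the projection on its eigenspace. Our last result uses the following hypothesis.
\begin{itemize}
\item[(H)] Each eigenfunction for $\mu_1$ attains its maximum over $\bar\Omega$ at exactly one point, its \emph{hot spot}, and its Hessian there is negative definite.
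\end{itemize}

\begin{theorem}[Generic blowup at the hot spot]\label{thm-hot}
Assume \textup{(H)}, \eqref{turing}, $\tau(p-1)<q$ and $\rho<\min(\rho_*,\frac N2)$. For every $\varrho>0$ there is $\e_0>0$ with the following property. Let $\e<\e_0$, and for \eqref{GM} let $D\ge\e^{-8}$. Let $g\in X$ satisfy $P_1g\neq0$. Then for all sufficiently small $\delta>0$ the solution with $u_0=1+\delta g$, $v_0=1$ blows up regularly at exactly one point. This point is within distance $\varrho$ of the hot spot of $P_1g$, and it lies on $\partial\Omega$ if the hot spot does.
\end{theorem}

\begin{remark}[Sharpness]
By the results of \cite{LCQ95,Jia06,LN09} quoted above, $\rho_*$ cannot be increased in Theorems \ref{thm-noise} and \ref{thm-fixed} for \eqref{GM} or \eqref{S}. For \eqref{NL}, the range $\rho<\rho_*$ is that of \cite{DKZ21}. These two theorems put no condition on $q$, $s$ or $\tau$. They cover the Turing range \eqref{turing} and, for small $\e$, the case $r\gamma=p-1$ left open in \cite{DKZ21}.
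\end{remark}

\begin{remark}[Balls]
Hypothesis (H) holds in a ball $B(0,R)$. The eigenfunctions are $f(|x|)\,e\cdot x/|x|$, with $f$ positive and increasing on $(0,R]$ and $f'(R)=0$. For $|e|=1$ the hot spot is $Re$, where the Hessian has eigenvalues $-f(R)/R^2$ and $f''(R)=(\frac{N-1}{R^2}-\mu_1)f(R)$. If $\mu_1\le\frac{N-1}{R^2}$, the equation for $f$ would make $|x|^{N-1}f'$ increasing, which contradicts $f'(R)=0$. So $f''(R)<0$.
\end{remark}

\begin{remark}[Open problems]
We expect the blowup point in Theorem \ref{thm-noise} to be unique with high probability, but we prove only finiteness. We do not locate it when $N=2$, and we do not treat $\rho=\rho_*$.
\end{remark}

\section{Formal approach}

This section fixes notation and explains the mechanism. Put
\[
\la=p-1,\qquad m=\frac p{p-1},\qquad \theta=v^{-q},\qquad z=\frac{u^{-\la}}\la,\qquad h(t)=\min_{\bar\Omega}z(\cdot,t).
\]
Peaks of $u$ are wells of $z$, and blowup means that $h$ reaches zero. Equation \eqref{act} becomes
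\begin{equation}\label{zeq}
\partial_tz=\e^2\Big(\Delta z-m\frac{|\nabla z|^2}z\Big)+\la z-\theta .
\end{equation}

\begin{center}\textbf{The linear stage}\end{center}
A perturbation of mean zero evolves approximately by $e^{\la t}e^{\e^2t\Delta}$. It needs a long time to reach size one. By then it has become a pattern $\phi$, normalized by $\max\phi=1$, which varies on a scale $\ell\gg\e$. We take this moment as the origin of time.

\begin{center}\textbf{The kinetic stage}\end{center}
Diffusion of the activator is now negligible, and \eqref{zeq} gives
\[
z\approx h(t)+\la^{-1}e^{\la t}(1-\phi).
\]
The inhibitor can fail to stop the peak for two reasons. The high peaks of a random pattern are so rare that $v$ stays close to $1$. For an eigenfunction the inhibitor does react. But if $\rho<\frac N2$, then $\av{u^r}\lesssim e^{-rt}\av{(1-\phi)^{-\rho}}$ decays: the peak narrows too quickly to sustain the inhibitor.

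\begin{center}\textbf{The blowup stage}\end{center}
Write $z\approx\zeta(t)+\frac12Q(t)y\cdot y$ near a well, with $y=(x-a)/\e$. To leading order, $\zeta'=-\theta^*$ and $Q'=-2mQ^2/\zeta$. Hence $Q^{-1}\sim\frac{2m}{\theta^*}|\ln(T-t)|\,I$ for any positive definite initial Hessian. This gives \eqref{profile}.

\section{Formulation of the problem}

The standard linear facts (P1)--(P4) that we use are listed in Section \ref{sec-par}.

\subsection{Linearization}
For $0<\ell\le1$ we give $X$ the norm
\[
\|f\|_\ell=\|f(\ell\,\cdot)\|_{C^{2,3/4}(\bar\Omega/\ell)} .
\]
Let $\bw=(w_1,w_2)=(u-1,v-1)$, with the second component omitted for \eqref{NL}. Each model reads $\partial_t\bw=\cL\bw+\mathcal N(\bw)$. Since $X$ is an algebra, uniformly in $\ell$, we have near the origin
\begin{equation}\label{quad}
\mathcal N(0)=0,\qquad\|\mathcal N(\bw)-\mathcal N(\bw')\|_\ell\le C(\|\bw\|_\ell+\|\bw'\|_\ell)\|\bw-\bw'\|_\ell .
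\end{equation}
For \eqref{GM}, $\cL$ acts on the eigenspace of $-\Delta$ with eigenvalue $\mu$ by
\[
\mathcal M_\mu=\begin{pmatrix}\la-\e^2\mu&-q\\ r/\tau&-(s+1+D\mu)/\tau\end{pmatrix}.
\]
If $D\mu$ is large and $2\tau\e^2\le D$, one eigenvalue of $\mathcal M_\mu$ is negative. The other one, $\la_\mu$, has an eigenvector $(1,c_\mu)$, and
\begin{equation}\label{eig}
\la_\mu=\la-\e^2\mu+O\big(\tfrac1{D\mu}\big),\qquad c_\mu=O\big(\tfrac1{D\mu}\big).
\end{equation}
The left eigenvector has the same form. For the shadow models, $\cL$ acts on functions $w_1$ of mean zero by $\la+\e^2\Delta$, so \eqref{eig} holds for $\mu>0$ with $D=\infty$. On constants it acts by $\mathcal M_0$ for \eqref{S} and by $\la-r\gamma$ for \eqref{NL}.

For the norm $\|\bw\|_{L^2}^2=\int_\Omega(rw_1^2+q\tau w_2^2)$ the off-diagonal part of $\cL$ is skew. So in all three models
\begin{equation}\label{diss}
(\cL\bw,\bw)_{L^2}\le\la\|\bw\|_{L^2}^2 .
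\end{equation}

\begin{lemma}\label{lem-semi}
Given $D_0>0$, there are $C$ and $n_0$, independent of $\e$, $\ell\le1$ and $D\ge D_0$, such that $\|e^{t\cL}\bw^0\|_\ell\le C(1+t)^{n_0}e^{\la t}\|\bw^0\|_\ell$ for all $t\ge0$.
\end{lemma}

\begin{proof}
For the shadow models, use \eqref{diss} for the means and (P2) for the rest.

For \eqref{GM}, take a finite chain of spaces $Y_0=L^2,Y_1,\dots,Y_{n_0}=X$. It consists of Lebesgue spaces up to $L^\infty$, then $C^{7/8}$ with the norm scaled by $\ell$, then $X$. By (P1) and (P2) it can be chosen so that $e^{t\Delta}$ is uniformly bounded on each $Y_i$ and has norm at most $C(1+t^{-15/16})$ from $Y_i$ to $Y_{i+1}$. Duhamel's formula gives
\begin{align*}
\|w_2(t)\|_{Y_{i+1}}&\le C\|\bw^0\|_\ell+C\int_0^t\big(1+(t-t')^{-15/16}\big)\|w_1(t')\|_{Y_i}\,dt',\\
\|w_1(t)\|_{Y_{i+1}}&\le Ce^{\la t}\|\bw^0\|_\ell+C\int_0^te^{\la(t-t')}\|w_2(t')\|_{Y_{i+1}}\,dt' .
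\end{align*}
In $Y_0$ the growth is at most $e^{\la t}$ by \eqref{diss}, and each step costs a factor $C(1+t)$.
\end{proof}

\subsection{Nondegenerate wells}

\begin{definition}
A function $f\ge0$ on $\bar\Omega$ is \emph{$(M,\ell)$-nondegenerate} if $\partial_\nu f=0$,
\[
\|f(\ell\,\cdot)\|_{C^{2,1/2}(\bar\Omega/\ell)}\le M,\qquad\text{and}\qquad \ell^2\nabla^2f\ge1/M\ \text{ on }\{f\le1/M\}.
\]
A set is \emph{$(c,\ell)$-separated} if its points are at least $c\ell$ apart, and each of them lies either on $\partial\Omega$ or at distance at least $c\ell$ from $\partial\Omega$.
\end{definition}

\begin{lemma}\label{lem-wells}
Let $f$ be $(M,\ell)$-nondegenerate. The following hold with constants depending only on $M$ and $\Omega$.
\begin{itemize}
\item[$(i)$] $\ell^2|\nabla f|^2\le Cf$. If $f(x)\le1/M$, there is a critical point $a$ with $f(a)\le f(x)$ and $|x-a|\le C\ell\sqrt{f(x)}$.
\item[$(ii)$] The set of critical points in $\{f\le1/M\}$ is $(c,\ell)$-separated.
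\item[$(iii)$] $|\{f\le\sigma\}|\le C\sigma^{N/2}$ for all $\sigma>0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $(i)$ and $(ii)$ we rescale to $\Omega/\ell$. The flow of $-\nabla f$ preserves the closed domain, by the Neumann condition, and it preserves $\{f\le1/M\}$. Along an orbit in this set,
\[
-C|\nabla f|^2\le\tfrac d{dt}|\nabla f|^2\le-\tfrac2M|\nabla f|^2 .
\]
So the orbit of $x$ converges to a critical point and has length at most $M|\nabla f(x)|$. Moreover $|\nabla f(x)|^2\le C\int_0^\infty|\nabla f|^2dt\le Cf(x)$. Where $f>1/M$ this inequality is trivial. This proves $(i)$.

At a critical point $a$ we have $\nabla f(x)=\nabla^2f(a)(x-a)+O(|x-a|^{3/2})$. So $\nabla f(x)\cdot(x-a)>0$ for $0<|x-a|<c$. This product vanishes if $x$ is another critical point, or if $x$ is a boundary point nearest to $a$. This proves $(ii)$.

In $\Omega$ there are therefore at most $C\ell^{-N}$ such critical points, and $(iii)$ follows from $(i)$.
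\end{proof}

The next result describes the blowup stage. It is proved in Section \ref{sec-core}.

\begin{proposition}[A priori estimates near blowup]\label{prop-core}
Given $M\ge1$ and $\varkappa\in(0,\frac12)$, there is $\eta\in(0,\frac12)$ with the following property. Let $\ell\le1$ and $b=\e^2/\ell^2\le\eta$. Let $u>0$ be a classical solution, not necessarily maximal, of
\begin{equation}\label{scalar}
\partial_tu=\e^2\Delta u+\theta(x,t)u^p\ \text{ in }\Omega\times(0,T),\qquad\partial_\nu u=0,
\end{equation}
and put $z=u^{-\la}/\la$, $h=\min z$. Assume that $z_0=z(\cdot,0)$ is $(M,\ell)$-nondegenerate, that $h_0=h(0)\le\eta$, and that $\theta$ is continuous with
\begin{equation}\label{hyptheta}
1-\eta\le\theta\le1,\qquad \e|\nabla\theta(x,t)|\le b^2h(t)^{\varkappa-1/2}.
\end{equation}
Then the following hold, with constants independent of $\e,\ell,h_0$ and $T$.
\begin{itemize}
\item[$(i)$] $h(t')+t'-t\le2h(t)$ for $t\le t'<T$. In particular $T-t\le2h(t)$.
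\item[$(ii)$] $\sqrt{z_0}-C\sqrt{h_0}\le\sqrt z\le\sqrt{z_0}$, and $\av{z(t)^{-\rho'}}\le C(\rho')$ for $0<\rho'<\frac N2$.
\item[$(iii)$] The set of blowup points at time $T$ is $(c,\ell)$-separated.
\item[$(iv)$] If $a$ is a blowup point and $\theta\to\theta^*$ as $(x,t)\to(a,T)$, then \eqref{profile} holds.
\end{itemize}
\end{proposition}

\subsection{Admissible initial data}
The three theorems follow from one statement, whose hypotheses concern only the linearized flow.

\begin{definition}\label{def-adm}
Consider one of the three models with $\rho<\rho_*$, and a sequence of solutions with $\e=\e_j$ and $D=D_j\ge D_0>0$. Suppose that they start from data $\bw_j^0$ at times $-S_j\to-\infty$, and let $\bW_j(t)=e^{(t+S_j)\cL}\bw_j^0$. The sequence is \emph{admissible} if there are $M\geq1$, scales $\ell_j\le1$ and functions $\phi_j\in X$ with $\max\phi_j=1$ such that:
\begin{itemize}
\item[(A0)] $\e_j/\ell_j\to0$, and for \eqref{GM} also $\ell_j^4=o(\e_j^3\sqrt{D_j})$;
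\item[(A1)] $\|\bW_j(t)\|_{\ell_j}\le Me^{3\la t/4}$ for $-S_j\le t\le0$;
\item[(A2)] $\|\bW_j(t)-\la^{-1}e^{\la t}(\phi_j,0)\|_{L^\infty}\to0$ for each $t\le0$;
\item[(A3)] $\|\phi_j\|_{\ell_j}\le M$, and $1-\phi_j$ is $(M,\ell_j)$-nondegenerate;
\item[(A4)] either (I) $\|\phi_j\|_{L^2}\to0$, or (II) $\rho<\frac N2$, $\la<r\gamma$, $\tau\la<q$ and, for \eqref{GM}, $D_j\to\infty$.
\end{itemize}
\end{definition}

\begin{proposition}[From the equilibrium to blowup]\label{prop-escape}
In an admissible sequence, the $j$-th solution blows up regularly for all large $j$. Its blowup set $\mathcal B_j$ is $(c,\ell_j)$-separated, with $c$ depending only on $M$ and the fixed parameters, and $\min_{\mathcal B_j}\phi_j\to1$. In case \textup{(I)} the blowup times tend to $0$.
\end{proposition}

This is proved in Section \ref{sec-escape}.

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{thm-noise}}
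Let
\[
\Gamma_\ell=(8\pi\ell^2)^{N/4}e^{\ell^2\Delta}\xi,\qquad \Lambda_\ell=\sqrt{2N_*|\ln\ell|},\qquad \mathsf d(x)=\dist(x,\partial\Omega)/\ell .
\]
The following lemma is proved in the Appendix.

\begin{lemma}[High peaks of the noise]\label{lem-gauss}
There is $M$ such that the following hold.
\begin{itemize}
\item[$(i)$] $\mathbb P(\|\Gamma_\ell\|_\ell>M\sigma)\le e^{-\sigma^2}$ for all $\ell\le1$ and $\sigma\ge\sqrt{\ln(2/\ell)}$.
\item[$(ii)$] $\max\Gamma_\ell/\Lambda_\ell\to1$ and $\|\Gamma_\ell\|_{L^2}/\Lambda_\ell\to0$ in probability as $\ell\to0$.
\item[$(iii)$] With probability tending to one, $-\ell^2\nabla^2\Gamma_\ell\ge\Lambda_\ell/M$ on $\{\Gamma_\ell\ge(1-1/M)\Lambda_\ell\}$.
\item[$(iv)$] For each $c>0$ there is $c'>0$ such that, with probability tending to one, $\{\Gamma_\ell\ge(1-c')\Lambda_\ell\}$ is contained in $\{\mathsf d<c\}$ if $N\ge3$, and in $\{\mathsf d>c\}$ if $N=1$.
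\end{itemize}
\end{lemma}

Take $\ell=\e\sqrt{t_\e+1}$ and $\phi=\Gamma_\ell/\max\Gamma_\ell$. We check Definition \ref{def-adm} with $S=t_\e$, after shifting time by $t_\e$. Condition (A0) holds because $t_\e\sim k|\ln\e|/\la$. All estimates below hold on events $\mathcal E_\e$ of probability tending to one, with deterministic constants and deterministic $o(1)$.

Apply Lemma \ref{lem-gauss}$(i)$ at the $O(|\ln\e|)$ scales $2^i\e\le1$, and use (P2) between them. This gives
\begin{equation}\label{allscales}
\|\Gamma_{\ell'}\|_{\ell}\le\max(1,\ell/\ell')^3\|\Gamma_{\ell'}\|_{\ell'}\le C\max(1,\ell/\ell')^3\sqrt{|\ln\e|}\qquad(\e\le\ell'\le1).
\end{equation}
With items $(ii)$ and $(iii)$ of the lemma, we obtain (A3) and case (I) of (A4).

Consider first the flow without inhibitor,
\[
W_1(t)=\e^ke^{\la t}e^{\e^2t\Delta}g_\e=\e^ke^{\la t}\big(8\pi(t+1)\big)^{-N/4}\,\Gamma_{\e\sqrt{t+1}} .
\]
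The time $t_\e$ is chosen so that $\la\e^ke^{\la t_\e}(8\pi(t_\e+1))^{-N/4}\Lambda_\ell\to1$. Hence $W_1(t_\e)=(1+o(1))\phi/\la$. Since $\frac{t_\e+1}{t+1}\le1+t_\e-t$, \eqref{allscales} gives
\[
\|W_1(t)\|_\ell\le C(1+t_\e-t)^{\frac N4+\frac32}e^{\la(t-t_\e)}\le Ce^{3\la(t-t_\e)/4}\qquad(0\le t\le t_\e).
\]
Also $|\partial_tW_1-\la W_1|\le C(\e/\ell)^2\|W_1\|_\ell$. So $(W_1,0)$ satisfies (A1) and (A2).

We now show that the inhibitor changes the linear flow very little. For $\ell'^2=\sigma+\e^2$ we have $e^{\sigma\Delta}g_\e=(8\pi)^{-N/4}(\e/\ell')^{N/2}\Gamma_{\ell'}$. By \eqref{allscales}, and by (P2) when $\ell'>1$,
\begin{equation}\label{smallresp}
\|e^{\sigma\Delta}g_\e\|_\ell\le C\e^{1/2}|\ln\e|^2(1+\sigma^{-1/4})\qquad(\sigma>0).
\end{equation}
For \eqref{GM}, put $W_2(t)=\frac r\tau\int_0^te^{\sigma(D\Delta-s-1)/\tau}W_1(t-\sigma)\,d\sigma$. By \eqref{smallresp}, $\|W_2(t)\|_\ell\le C\e^{k+1/3}e^{\la t}$. The pair $(W_1,W_2)$ solves the linearized system up to the error $qW_2$ in the first equation. For the shadow models, $(W_1,0)$ solves it up to an error $O(|\av{W_1}|)$, which obeys the same bound by \eqref{smallresp}. In all cases Lemma \ref{lem-semi} yields
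\[
\|e^{t\cL}(\e^kg_\e,0)-(W_1(t),0)\|_\ell\le C\e^{k+1/4}e^{\la t}=o(1)\,e^{\la(t-t_\e)}\qquad(0\le t\le t_\e).
\]
This proves (A1) and (A2).

Thus every sequence $\e_j\to0$, with outcomes chosen in $\mathcal E_{\e_j}$, is admissible. So the conclusions of Proposition \ref{prop-escape} hold on all of $\mathcal E_\e$ for small $\e$. This gives $(i)$ and $(ii)$.

For $(iii)$, apply Lemma \ref{lem-gauss}$(iv)$ with the constant $c$ of Proposition \ref{prop-escape}. The blowup points satisfy $\phi\geq1-o(1)$. If $N\ge3$, they therefore have $\mathsf d<c$, and they lie on $\partial\Omega$ by separation. If $N=1$, they have $\mathsf d>c$. \qed

\subsection{Proof of Theorem \ref{thm-fixed}}
Choose a radial $\phi^0\in C_c^\infty(\R^N)$ with integral zero, whose maximum equals $1$, is attained only at $0$, and is nondegenerate. Then $\phi^0=\Delta\psi$ for some radial $\psi\in C_c^\infty(\R^N)$. Let $\ell=\e^{4/5}$ and $f=\phi^0((\cdot-x_0)/\ell)$. Let $\Pi_\mu$ be the spectral projections of $-\Delta$, and let $\Pi$ be their sum over the band
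\[
|\ln\e|^{-1}\le\ell^2\mu\le|\ln\e| .
\]

For a large fixed $n$, elliptic regularity on $\Omega/\ell$ and the Sobolev inequality give
\[
\|\cdot\|_\ell\le C|\cdot|_n,\qquad\text{where }|f|_n=\ell^{-N/2}\|(1-\ell^2\Delta)^nf\|_{L^2}.
\]
We have $|f|_{n+1}\le C$, and $f$ is $\ell^2\Delta$ applied to a function with the same bound. These two facts control the high and the low frequencies, so $|f-\Pi f|_n\le C/|\ln\e|$. Hence $\phi=\Pi f/\max\Pi f$ satisfies (A3) and case (I) of (A4). Condition (A0) is clear.

By \eqref{eig}, $\la_\mu\to\la$ and $c_\mu\to0$ uniformly on the band. Estimating in $|\cdot|_n$, we see that the linear solution
\[
\bW(t)=\la^{-1}\sum_\mu e^{\la_\mu t}(1,c_\mu)\,\Pi_\mu\phi
\]
satisfies (A1) on $(-\infty,0]$, and (A2).

For $S\ge1/\e$, let $\mathcal O_{\e,S}$ be the open $\|\cdot\|_\ell$-ball of radius $e^{-2\la S}$ about $\bW(-S)$. By Lemma \ref{lem-semi}, every sequence of data $\bw_j^0\in\mathcal O_{\e_j,S_j}$ with $\e_j\to0$ is admissible. By Proposition \ref{prop-escape}, its blowup points satisfy $|a-x_0|=o(\ell_j)$ and are $c\ell_j$ apart. So there is only one. The conclusion therefore holds on $\mathcal O_{\e,S}$ for all small $\e$ and all $S\ge1/\e$. For fixed $\e$, these balls shrink to $\bw=0$ as $S\to\infty$. \qed

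\subsection{Proof of Theorem \ref{thm-hot}}
Suppose that the theorem fails. Then there are $\e_j\to0$, $D_j\ge\e_j^{-8}$ and $g_j$ such that, for each $j$, the conclusion fails for arbitrarily small $\delta$. Put $\ell_j=1$ and $\phi_j=P_1g_j/\max P_1g_j$. Along a subsequence, $\phi_j$ converges smoothly to an eigenfunction $\phi$. So (H) gives (A3). Condition (A0) and case (II) of (A4) hold by assumption.

By \eqref{turing} and \eqref{eig}, the eigenvalue $\la_j=\la_{\mu_1}$ of $\cL$ is semisimple and strictly dominant for large $j$. Moreover $\la_j\to\la$ and $c_j=c_{\mu_1}\to0$. For fixed $j$ we therefore have
\[
e^{t\cL}(g_j,0)=\alpha_je^{\la_jt}\big((1,c_j)\phi_j+\mathbf r_j(t)\big),
\]
where $\alpha_j>0$, and $\mathbf r_j(t)$ is bounded in $X$ and tends to $0$ as $t\to\infty$. Define $S$ by $\la\delta\alpha_je^{\la_jS}=1$. Started at time $-S$, the linear solution is
\[
\la^{-1}e^{\la_jt}\big((1,c_j)\phi_j+\mathbf r_j(t+S)\big).
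\]
As $\delta\to0$ we have $S\to\infty$, and $\sup_{-S\le t\le0}e^{(\la_j-3\la/4)t}\|\mathbf r_j(t+S)\|_1\to0$. Choose $\delta_j$ for which the conclusion fails, so small that $S\ge j$ and this supremum is at most $1/j$. The resulting sequence is admissible.

By Proposition \ref{prop-escape}, all blowup points converge to the hot spot of $\phi$. So do the hot spots of the $\phi_j$. As the blowup set is $(c,1)$-separated, for large $j$ it consists of one point, which lies on $\partial\Omega$ if the hot spot of $\phi_j$ does. This contradicts the choice of $\delta_j$. \qed

\section{Control of the inhibitor}\label{sec-escape}

We prove Proposition \ref{prop-escape}, mostly omitting the index $j$.

\subsection{The linear stage}
Lemma \ref{lem-semi} gives $\|e^{t\cL}\|\le Ce^{5\la t/4}$. By \eqref{quad} and (A1), the map
\[
\bw\mapsto\bW(t)+\int_{-S}^te^{(t-t')\cL}\mathcal N(\bw(t'))\,dt'
\]
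is a contraction on the ball of radius $2M$ for the norm $\sup_{-S\le t\le-t_M}e^{-3\la t/4}\|\bw(t)\|_\ell$, provided that $t_M$ is large in terms of $M$. Hence
\begin{equation}\label{linstage}
\|\bw(t)-\bW(t)\|_\ell\le Ce^{3\la t/2}\qquad(-S\le t\le-t_M).
\end{equation}

\subsection{The kinetic stage}
Fix a small $h_0>0$ and a time $t^+\geq1$. Let $\hat t$ be the first time at which $h=h_0$, and let $J=[-S,\min(\hat t,t^+)]$. Below, $o(1)$ refers to $j\to\infty$ with $h_0$ and $t^+$ fixed. It is uniform in $x$, and in $t\in J$ bounded from below. Constants $C_*$ may depend on $h_0$ and $t^+$, while $C$ and $c$ do not.

On $J$ we have $u\le C_*$. Also $u\ge ce^{-t}$ for $t\ge-t_M$. By comparison with constants, $1/C_*\le v\le C_*$. So the solution exists on $J$. While $(u,v)$ stays in this range, the reaction terms are bounded in $\|\cdot\|_\ell$ by $C_*(\|u\|_\ell+\|v\|_\ell)$, by the composition estimate in H\"older spaces. Then \eqref{linstage}, (P2) and Gronwall's lemma give $\|u\|_\ell+\|z\|_\ell\le C_*$ on $J$. By \eqref{zeq} and (A0),
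\begin{equation}\label{ode}
\partial_tz=\la z-\theta+o(1).
\end{equation}
For \eqref{GM}, Duhamel's formula on $[t-1,t]$ and (P2) give
\begin{equation}\label{gradv}
\|\nabla v(t)\|_{L^\infty}\le C_*D^{-1/2}.
\end{equation}

We claim that $v=\av v+o(1)$, and that $v=1+o(1)$ in case (I). In case (II) the claim is trivial or follows from \eqref{gradv}. In case (I), note that $\|\mathcal N(\bw)\|_{L^2}\le C_*\|\bw\|_{L^\infty}\|\bw\|_{L^2}$ and $\int_J\|\bw\|_{L^\infty}\le C_*$. Fix $t'\ge t_M$. For $t\geq-t'$, \eqref{diss}, \eqref{linstage} and (A2) give
\[
\|\bw(t)\|_{L^2}\le C_*e^{\la t'}\|\bw(-t')\|_{L^2}\le C_*e^{-\la t'/2}+o(1).
\]
Since $t'$ is arbitrary, $\|\bw(t)\|_{L^2}=o(1)$. This gives $v=1+o(1)$ directly for the shadow models, and by \eqref{gradv} for \eqref{GM}.

Now subtract \eqref{ode} at two points $x,x'$, and integrate from $-t'$. By \eqref{linstage} and (A2),
\[
e^{-\la t}\big(z(x,t)-z(x',t)\big)=\la^{-1}\big(\phi(x')-\phi(x)\big)+O(e^{-\la t'/2})+o(1).
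\]
Again $t'$ is arbitrary, so
\begin{equation}\label{shape}
z(x,t)=h(t)+\la^{-1}e^{\la t}(1-\phi(x))+o(1).
\end{equation}
The error is bounded in $\|\cdot\|_\ell$. By interpolation it tends to zero in the scaled $C^{2,1/2}$ norm.

We next show that $t^+$ can be chosen independently of $h_0$ so that, for large $j$,
\begin{equation}\label{reach}
-t_M\le\hat t<t^+,\qquad c\le v(\cdot,\hat t)\le C .
\end{equation}
In case (I), the same integration of \eqref{ode} gives $\la h=1-e^{\la t}+o(1)$. So \eqref{reach} holds, and
\begin{equation}\label{hatt}
\hat t\to\la^{-1}\ln(1-\la h_0).
\end{equation}

In case (II), let $t\in J$, $t\ge-t_M$. Since $h\ge h_0$, \eqref{shape} gives $\la z\ge e^{\la t}(1-\phi)$ for large $j$. By Lemma \ref{lem-wells}$(iii)$ and $\rho<\frac N2$,
\[
\av{u^r}\le e^{-rt}\av{(1-\phi)^{-\rho}}\le Ce^{-rt}.
\]
In all three models, $Y=\av v^{s+1}$ satisfies $\frac\tau{s+1}Y'=-Y+\av{u^r}+o(1)$. The hypotheses in (II) say that $\la/\gamma<\min(r,\frac{s+1}\tau)$. Therefore $Y\le Ce^{-\la t/\gamma}$ for large $j$, and so $\theta\ge ce^{\la t}$. Now \eqref{ode} gives
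\[
0<e^{-\la t}z\le C-c(t+t_M)+o(1).
\]
For $t^+$ large this forces $\hat t<t^+$. We fix such a $t^+$. The lower bound on $v$ follows by comparison from $u\ge ce^{-t^+}$. This proves \eqref{reach}.

\subsection{The blowup stage}
Let $K=\av{v(\hat t)}^{-q}/(1-\eta/2)$, where $\eta\in(0,\frac12)$ is fixed below. Put
\[
\tilde u=K^{1/\la}e^{t-\hat t}u,\qquad \tilde\theta=K^{-1}e^{-\la(t-\hat t)}\theta,\qquad\tilde z=K^{-1}e^{-\la(t-\hat t)}z,\qquad \tilde h=\min\tilde z.
\]
Then $\tilde u$ solves \eqref{scalar} with coefficient $\tilde\theta$. By \eqref{shape}, \eqref{reach} and (A3), $\tilde z(\cdot,\hat t)$ is $(M_1,\ell)$-nondegenerate for large $j$, with $M_1$ independent of $h_0$ and $\eta$. Take $\varkappa=\min(\frac14,1-\rho)$ for \eqref{GM}, and $\varkappa=\frac14$ otherwise. Let $\eta$ be given by Proposition \ref{prop-core} for $M_1$ and $\varkappa$. Then take $h_0$ small, and finally $j$ large.

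At time $\hat t$ we have $\tilde\theta=1-\eta/2+o(1)$. For \eqref{GM}, (A0) says that $\e D^{-1/2}=o(b^2)$. So, by \eqref{gradv}, $\tilde\theta$ satisfies \eqref{hyptheta} strictly at time $\hat t$. Let $[\hat t,T)$ be the largest interval on which the solution exists and $\tilde\theta$ satisfies \eqref{hyptheta}. Proposition \ref{prop-core} applies on it. In particular $T-\hat t\le Ch_0$, $\tilde h(t)\ge(T-t)/2$ and $c\le v\le C$. We claim that, for some $\alpha>0$,
\begin{equation}\label{frozen}
|v(x,t)-\av{v(\hat t)}|\le Ch_0^\alpha+o(1)\qquad(\hat t\le t<T).
\end{equation}

\emph{Model \eqref{GM}.} We have $u^r\le C(T-t)^{-\rho}$, which is integrable in time. Duhamel's formula gives \eqref{frozen}, and shows that $v$ extends continuously to $t=T$. Since $\rho\le1-\varkappa$, (P2) and Proposition \ref{prop-core}$(i)$ also give
\[
\sqrt D\,\|\nabla v(t)\|_{L^\infty}\le C_*+C\int_0^\infty\sigma^{-1/2}\big(\tilde h(t)+\sigma\big)^{\varkappa-1}d\sigma\le C_*\tilde h(t)^{\varkappa-1/2}.
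\]
So the gradient bound in \eqref{hyptheta} holds with an extra factor $o(1)$.

\emph{Model \eqref{S}.} Choose $0<\rho'<\frac N2$ with $0\le\rho-\rho'<1$. By Proposition \ref{prop-core}$(ii)$, $\av{u^r}\le C(T-t)^{\rho'-\rho}$, which is integrable. Again \eqref{frozen} holds, and $v$ has a limit at $T$.

\emph{Model \eqref{NL}.} Choose $\alpha\in(0,\frac12)$ with $\rho+\alpha<\frac N2$. By Proposition \ref{prop-core}$(ii)$,
\[
0\le\tilde z^{-\rho}-\tilde z(\cdot,\hat t)^{-\rho}\le C\tilde z^{-\rho}\min\big(1,\sqrt{h_0/\tilde z}\big)\le Ch_0^\alpha\,\tilde z^{-\rho-\alpha},
\]
and $\av{\tilde z^{-\rho-\alpha}}\le C$. This gives \eqref{frozen}. By parabolic regularity, $u(x,t)$ converges as $t\to T$ outside the finite blowup set. As $u^r$ is uniformly integrable, $v$ has a limit at $T$.

For small $h_0$ and large $j$, these estimates improve \eqref{hyptheta} strictly. Hence $T$ is the maximal existence time. Since $v$, $1/v$ and $1/u$ stay bounded, $u$ blows up at time $T$. Items $(iii)$ and $(iv)$ of Proposition \ref{prop-core} show that the blowup is regular and that $\mathcal B_j$ is separated; here we use $\tilde z/\tilde\theta=z/\theta$.

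By item $(ii)$, $z(a,\hat t)\le Ch_0$ at each blowup point. So $\phi(a)\ge1-Ch_0-o(1)$ by \eqref{shape}. Since $h_0$ can be taken arbitrarily small, $\min_{\mathcal B_j}\phi_j\to1$. For the same reason, \eqref{hatt} gives $T\to0$ in case (I). \qed

\section{A priori estimates near blowup}\label{sec-core}

We prove Proposition \ref{prop-core}. Replace $x$ by $x/\e$. The equation becomes $\partial_tu=\Delta u+\theta u^p$ on $G=\Omega/\e$, that is,
\begin{equation}\label{zcore}
\partial_tz=\Delta z-m|\nabla z|^2/z-\theta .
\end{equation}
The length $\ell$ becomes $b^{-1/2}$, and $|\nabla\theta|\le b^2h^{\varkappa-1/2}$. Note that $\e\le\sqrt b$.

We choose constants in the following order. First $M'=4mM$. Then $L\ge4\sqrt{M'}$ is large, depending on $M$. Then $\omega$ is small, and finally $\eta$ is small. Until the end of Subsection \ref{ss-next}, constants $C$ do not depend on $\omega$, while constants $C_\omega$ may.

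\subsection{The induction}
Put
\[
h_n=\omega^nh_0,\quad b_n=\frac1{b^{-1}+n|\ln\omega|},\quad R_n=\sqrt{\frac{h_n}{b_n}},\quad F_n=b_n+2^{-n}b^{1/4}.
\]
Let $t_n$ be the first time at which $h=h_n$, if there is one. Since $b/b_n\le1+n$ and $h_n^\varkappa\le4^{-n}$,
\begin{equation}\label{Fn}
b^2h_n^\varkappa+b_n\e\sqrt{h_n}\le CF_nb_n^{5/4}.
\end{equation}
Define $E_0=Ch_0^{1/4}$ and $E_{n+1}=\frac14E_n+C_\omega F_n$, with constants fixed by the proof below. Then
\begin{equation}\label{En}
E_n\le4^{-n}E_0+C_\omega F_n .
\end{equation}
So $E_n$ and $F_n$ tend to $0$ as $n\to\infty$, and they are uniformly small when $\eta$ is small.

\begin{definition}
A point $a\in\bar G$ is a \emph{well of level $n$} if $\nabla z(a,t_n)=0$ and, with $\zeta_n=z(a,t_n)$ and $Q_n=\nabla^2z(a,t_n)$:
\begin{itemize}
\item[(W1)] $\zeta_n\le6h_n$ and $b_n/M'\le Q_n\le M'b_n$;
\item[(W2)] for $x\in\bar G$ with $|x-a|\le3LR_n$,
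\[
\big|z(x,t_n)-\zeta_n-\tfrac12Q_n(x-a)\cdot(x-a)\big|\le E_nh_n\big(|x-a|/R_n\big)^{5/2};
\]
\item[(W3)] either $a\in\partial G$ or $\dist(a,\partial G)>3LR_n$.
\end{itemize}
\end{definition}

We show by induction that, whenever $t_n$ exists, there is a finite set $A_n$ of wells of level $n$ such that
\begin{equation}\label{cover}
z(x,t_n)\le4h_n\quad\Longrightarrow\quad\dist(x,A_n)\le LR_n .
\end{equation}
Let $A_0$ be the set of critical points of $z_0$ in $\{z_0\le4h_0\}$. It has these properties by Lemma \ref{lem-wells} and Taylor's formula. It is $(c,b^{-1/2})$-separated in $G$, so $\#A_0\le C|G|b^{N/2}$.

\subsection{Estimates on one step}
Assume the claim at level $n$, and let $a\in A_n$. Rescale by
\[
y=\frac{x-a}{\sqrt{h_n}},\qquad\sigma=\frac{t-t_n}{h_n},\qquad Z=\frac z{h_n},\qquad U=(\la Z)^{-1/\la}.
\]
Then $\partial_\sigma U=\Delta U+\theta U^p$ on a domain $G_n$ whose boundary has curvature $O(\e\sqrt{h_n})$. We consider times with $0\le\sigma\le1-\omega/2$ and $t<T$, and with $t\le t_{n+1}$ if $t_{n+1}$ exists. On this range, comparison with the ODE and \eqref{hyptheta} give
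\begin{equation}\label{low}
Z\ge1-\sigma,\qquad|\nabla_y\theta|\le C_\omega b^2h_n^\varkappa\qquad\text{on all of }G_n .
\end{equation}

Let $P=\zeta(\sigma)+\frac12Q(\sigma)y\cdot y$, where
\begin{equation}\label{riccati}
\zeta'=\tr Q-\theta(0,\sigma),\qquad Q'=-2mQ^2/\zeta,\qquad\zeta(0)=\zeta_n/h_n,\qquad Q(0)=Q_n .
\end{equation}
Then $Q(\sigma)^{-1}=Q_n^{-1}+2m\big(\int_0^\sigma\zeta^{-1}\big)I$, and
\begin{equation}\label{zeta}
\zeta\geq1-\sigma,\qquad -1\le\zeta'\le-1+C\eta,\qquad|Q-Q_n|\le C_\omega b_n^2 .
\end{equation}
Let $\bar U=(\la P)^{-1/\la}$. Let $\chi$ be a standard cutoff, equal to $1$ for $|y|\le\frac52Lb_n^{-1/2}$ and supported in $|y|\le3Lb_n^{-1/2}$. The difference $d=U-\chi\bar U$ solves
\[
\partial_\sigma d-\Delta d=Vd+f,\qquad V=p\theta\int_0^1(\chi\bar U+\vartheta d)^{\la}\,d\vartheta .
\]
By \eqref{low} and \eqref{zeta}, $0\le V\le m/(1-\sigma)$. Where $\chi=1$, \eqref{riccati} gives
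\begin{equation}\label{resid}
f=\bar U^p\Big[\theta(y,\sigma)-\theta(0,\sigma)+m|Qy|^2\Big(\frac1P-\frac1\zeta\Big)\Big],
\end{equation}
so $|f|\le C_\omega(b^2h_n^\varkappa|y|+b_n^3|y|^4)$ there.

If $a\notin\partial G$, then $\partial_\nu d=0$ by (W3). Suppose that $a\in\partial G$. Differentiating $\nabla z\cdot\nu=0$ along the boundary at the critical point $a$, we see that $\nu(0)$ is an eigenvector of $Q_n$. It is therefore an eigenvector of $Q(\sigma)$. On $\partial G_n$ we have $|\nu(y)-\nu(0)|\le C\e\sqrt{h_n}|y|$ and $|y\cdot\nu(0)|\le C\e\sqrt{h_n}|y|^2$. Hence, where $\chi=1$,
\begin{equation}\label{flux}
|\partial_\nu d|=\bar U^p|Qy\cdot\nu(y)|\le C_\omega b_n\e\sqrt{h_n}\,|y|^2 .
\end{equation}
For $|y|\le3$, the same computation bounds $\partial_\nu d$, $\partial_\sigma\partial_\nu d$ and their tangential derivatives by $C_\omega b_n\e\sqrt{h_n}$.

By (W2) and \eqref{Fn}, for $|y|\le\frac52Lb_n^{-1/2}$ we thus have
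\[
|d(y,0)|\le CE_nb_n^{5/4}|y|^{5/2},\qquad|f|+|\partial_\nu d|\le C_\omega F_nb_n^{5/4}(1+|y|)^{5/2}.
\]
Elsewhere these quantities are at most $C_\omega$. Since $V\le m/(1-\sigma)$, the function $(1-\sigma)^m|d|$ lies below the solution of the heat equation with initial value $|d(\cdot,0)|$, source $|f|$ and flux $|\partial_\nu d|$. We estimate that solution by (P1) for $|y|\le2Lb_n^{-1/2}$. The region $|y'|\ge\frac52Lb_n^{-1/2}$ contributes at most $C_\omega e^{-c/b_n}\le C_\omega b_n^{9/4}$. We obtain
\begin{equation}\label{dest}
(1-\sigma)^m|d|\le\cA\,(1+|y|)^{5/2},\qquad\cA:=(CE_n+C_\omega F_n)\,b_n^{5/4}.
\end{equation}
The constant in front of $E_n$ does not depend on $\omega$; this is what will give a contraction. In particular $|d|\le C_\omega(E_n+F_n)$, so $\frac12\le U/\bar U\le2$. Therefore
\begin{equation}\label{Zest}
|Z-P|\le C\cA\Big(\frac P{1-\sigma}\Big)^m(1+|y|)^{5/2}\le\frac\omega{200}\qquad(|y|\le2Lb_n^{-1/2}).
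\end{equation}

By \eqref{cover}, (W1) and (W2), the minimum of $z(\cdot,t_n)$ is attained at a well. For that well $\zeta(0)=1$. So \eqref{low}, \eqref{zeta} and \eqref{Zest} give
\begin{equation}\label{hstep}
1-\sigma\le h(t)/h_n\le1-\sigma+\omega/100 .
\end{equation}
The right side is less than $\omega$ at $\sigma=1-\omega/2$. So our time range is all of $[t_n,t_{n+1}]$ if $t_{n+1}$ exists, and all of $[t_n,T)$ otherwise.

Next let $x$ lie outside $\mathcal U_n=\{\dist(\cdot,A_n)<2LR_n\}$. By \eqref{cover}, $z(\cdot,t_n)\ge4h_n$ on $B(x,LR_n)$. The function $\big(U-(\la(4-\sigma))^{-1/\la}\big)_+$ is a bounded subsolution of a heat equation with potential $C_\omega$, and it vanishes initially on this ball. By (P1) it is at most $C_\omega e^{-c/b_n}$ at the center. Hence $Z\ge3.9-\sigma$ there, and \eqref{hstep} gives, throughout the step,
\begin{equation}\label{outside}
z(x,t)\ge3h(t)\quad\text{and}\quad z(x,t)\geq2h_n\qquad(x\notin\mathcal U_n).
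\end{equation}

\subsection{The next level}\label{ss-next}
Suppose that $t_{n+1}$ exists. It corresponds to a time $\sigma_1\in[1-\omega,1-\omega/2]$. We discard the wells with $\zeta(\sigma_1)>5\omega$. For each remaining well we construct one successor.

By \eqref{zeta}, a remaining well satisfies
\begin{equation}\label{active}
1-\sigma\le\zeta(\sigma)\le1-\sigma+5\omega\le11(1-\sigma).
\end{equation}
On $G_n\cap B(0,3)$ put $w=\zeta^md$. Then $|w|\le C\cA$ by \eqref{dest}, and
\[
\partial_\sigma w-\Delta w=\tilde Vw+\zeta^mf,\qquad\tilde V=V+m\zeta'/\zeta .
\]
Since $p\bar U^\la=m/P$, the leading terms $\pm m\theta(0,\sigma)/\zeta$ of $\tilde V$ cancel, and $|\tilde V|\le C_\omega b$. As $U\le C_\omega$ on $G_n$, (P2) gives $|\nabla U|\le C_\omega$ for $\sigma\ge\frac14$. So $|\nabla\tilde V|\le C_\omega$ at these times, and $\|\tilde V\|_{C^{3/4}}\le1$ by interpolation. By \eqref{resid} and \eqref{flux}, the Lipschitz norm of $f$ and the norms of the flux are at most $C_\omega F_nb_n^{5/4}$ on this ball. We enlarge $C_\omega$ in $\cA$ and apply (P3) on $[\sigma_1-\frac12,\sigma_1]$. It gives $\|w(\sigma_1)\|_{C^{2,1/2}(G_n\cap B(0,2))}\le C\cA$.

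Now
\[
Z-P=-w\cdot\zeta^{-m}\int_0^1(\bar U+\vartheta d)^{-p}\,d\vartheta ,
\]
and at time $\sigma_1$ the second factor differs from $\la^m$ by at most $C_\omega b$ in $C^{2,1/2}$. Hence
\begin{equation}\label{schauder}
\|(Z-P)(\cdot,\sigma_1)\|_{C^{2,1/2}(G_n\cap B(0,2))}\le C\cA .
\end{equation}

Let $y_1$ minimize $Z(\cdot,\sigma_1)$ over $\bar B(0,1)$ if $a\notin\partial G$, and over $\bar B(0,1)\cap\partial G_n$ if $a\in\partial G$. Since $\cA\ll b_n$, we have $|y_1|\le\frac12$. So $y_1$ is a critical point; in the boundary case we use the Neumann condition. The \emph{successor} of $a$ is $a'=a+\sqrt{h_n}\,y_1$, and $A_{n+1}$ is the set of successors. Property (W3) and the bound $\zeta_{n+1}\le6h_{n+1}$ are immediate. Also $\mathcal U_{n+1}\subset\mathcal U_n$.

\emph{Proof of \textup{(W2)}.} As $P$ is quadratic, $Z$ and $Z-P$ have the same second order Taylor remainder at $y_1$. For $|y-y_1|\le1$ it is at most $C\cA|y-y_1|^{5/2}$, by \eqref{schauder}. For $1\le|y-y_1|\le3L\sqrt{\omega/b_{n+1}}$ we have $P\le C\omega\le C(1-\sigma_1)$, and the same bound follows from \eqref{Zest} and \eqref{schauder}. In the original variables the remainder is therefore at most
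\[
(CE_n+C_\omega F_n)\,h_n\Big(\frac{|x-a'|}{R_n}\Big)^{5/2}\le2\omega^{1/4}(CE_n+C_\omega F_n)\,h_{n+1}\Big(\frac{|x-a'|}{R_{n+1}}\Big)^{5/2}.
\]
We take $\omega$ so small that $2C\omega^{1/4}\le\frac14$. This gives (W2) and fixes the recursion for $E_n$.

\emph{Proof of \textup{(W1)}.} By \eqref{riccati} and \eqref{schauder},
\begin{equation}\label{Qrec}
Q_{n+1}^{-1}=Q_n^{-1}+\iota_nI+O(\cA b_n^{-2}),\qquad\iota_n=2m\int_0^{\sigma_1}\frac{d\sigma}\zeta .
\end{equation}
By \eqref{active}, $\iota_n=2m|\ln\omega|+O(1)$, so $|\ln\omega|\le\iota_n\le3m|\ln\omega|$. By \eqref{En},
\begin{equation}\label{Qerr}
\cA b_n^{-2}\le C_\omega\big(b_n^{1/4}+(1+n)2^{-n}b^{-3/4}\big).
\end{equation}
Sum \eqref{Qrec} over the ancestors of $a'$, starting from $\frac1{Mb}\le Q_0^{-1}\le\frac Mb$. The main terms lie between $1/(Mb_{n+1})$ and $3mM/b_{n+1}$. The errors add up to at most $C_\omega b^{1/4}/b_{n+1}$. For small $\eta$ this gives (W1).

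\emph{Proof of \eqref{cover}.} Let $z(x,t_{n+1})\le4h_{n+1}$. By \eqref{outside}, $x$ is within $2LR_n$ of some $a\in A_n$. By \eqref{Zest}, $P(y,\sigma_1)\le5\omega$ for this well. So $a$ was not discarded, and $|y|^2\le11M'\omega/b_n$. Hence $|x-a'|\le LR_{n+1}$. This completes the induction.

\subsection{Estimates away from the wells}
From now on $\omega$ is fixed. Let $t\le t'<T$ with $t$ in step $n$. By \eqref{hstep}, the function $h(t)+t$ varies by at most $h_{i+1}/100$ on step $i$. Summing over $i\ge n$, we get
\begin{equation}\label{H}
H(t):=h(t')+t'-t\le1.1\,h(t).
\end{equation}
This proves $(i)$.

\begin{lemma}[Barrier]\label{lem-barrier}
Let $\mathcal O$ be relatively open in $\bar G$ and disjoint from $\mathcal U_n$. Let $\Psi\ge0$ be a $C^2$ function on $\bar{\mathcal O}$ which vanishes on the relative boundary and satisfies the Neumann condition. Assume that $z(\cdot,t_n)\ge3h_n+\Psi$ in $\mathcal O$, and that $-\Delta\Psi\le\frac12$ and $m|\nabla\Psi|^2\le\frac12\Psi$. Then $z\ge\Psi$ in $\mathcal O\times[t_n,T)$.
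\end{lemma}

\begin{proof}
Fix $t'\in(t_n,T)$. As $H'=-1$ and $\theta\le1$, the function $2H+\Psi$ is a positive subsolution of \eqref{zcore} on $[t_n,t']$. It lies below $z$ at time $t_n$. It lies below $z$ on the relative boundary by \eqref{outside} and \eqref{H}, because the sets $\mathcal U_i$ decrease. We conclude by the comparison principle for $u$.
\end{proof}

If $\dist(x,A_n)\ge3LR_n$, apply the lemma with $\Psi=h_n\chi^2$, where $\chi$ is the cutoff of (P4) for $B(x,LR_n)$. Since $h\ge h_n$ before time $t_n$, we obtain
\begin{equation}\label{forever}
\dist(x,A_n)\ge3LR_n\quad\Longrightarrow\quad z(x,t)\ge h_n\ \text{ for all }t<T .
\end{equation}

By (W1) and (W2), $z_0\le C_1h_0$ on $\mathcal U_0$ for some $C_1\ge3$. On $\mathcal O=\{z_0>C_1h_0\}$ let $\Psi=(\sqrt{z_0}-\sqrt{C_1h_0})^2$. This is a convex function of $z_0$ with slope in $[0,1]$, so $-\Delta\Psi\le Cb$. Also $|\nabla\Psi|^2/\Psi=|\nabla z_0|^2/z_0\le Cb$ by Lemma \ref{lem-wells}. So Lemma \ref{lem-barrier} gives $\sqrt z\ge\sqrt{z_0}-\sqrt{C_1h_0}$. Moreover $z_0$ is a supersolution of \eqref{zcore}, so $z\le z_0$.

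It follows that $\{z(t)\le\sigma\}\subset\{z_0\le C\sigma\}$ for $\sigma\ge h_0$. This set has measure at most $C|G|\sigma^{N/2}$ by Lemma \ref{lem-wells}. For the lower levels, \eqref{forever} gives
\[
|\{z(t)<h_n\}|\le C\,\#A_0\,R_n^N\le C|G|\big((1+n)h_n\big)^{N/2};
\]
the set is empty if $t_n$ does not exist. Summing over the levels proves $(ii)$.

If $u$ blows up at time $T$, then all the $t_n$ exist and $t_n\to T$. By \eqref{forever}, each blowup point $a$ is the limit of a chain of successive wells $a_n\in A_n$, and $|a_n-a|\le\sqrt{h_n}$. Each point of $A_0$ starts at most one chain, and a chain which starts on $\partial G$ stays on $\partial G$. So $(iii)$ follows from the separation of $A_0$.

\subsection{The profile}
Follow the chain converging to $a$, and let $n\to\infty$. By \eqref{riccati} and \eqref{schauder},
\[
\zeta_n-\zeta_{n+1}=\theta^*(t_{n+1}-t_n)+o(h_n),\qquad\iota_n=\frac{2m}{\theta^*}\ln\frac{\zeta_n}{\zeta_{n+1}}+o(1).
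\]
The error \eqref{Qerr} tends to zero. Summing, and using $h_n\le\zeta_n\le6h_n$, we get
\begin{equation}\label{asym}
\zeta_n=\theta^*(T-t_n)+o(h_n),\qquad Q_n=\frac{\theta^*}{2m|\ln h_n|}\big(I+o(1)\big).
\end{equation}

Let $(x,t)\to(a,T)$. Let $n$ be the largest integer with $t_n\le t$ and $|x-a|\le R_n$. Then $n\to\infty$, and either $t<t_{n+1}$ or $|x-a|>R_{n+1}$. In both cases
\begin{equation}\label{cyl}
z\ge h_{n+2}\quad\text{on }\big(\bar G\cap B(x,R_{n+1}/4)\big)\times[t_n,t].
\end{equation}
In the first case this is trivial. In the second it follows from \eqref{forever} at level $n+2$, since $\omega$ is small and the other chains stay away from $a$.

Rescale this cylinder by $\sqrt{h_n}$ in space and by $h_n$ in time. The rescaled solutions $U$ are uniformly bounded on balls of radius tending to infinity, over time intervals of length at most $2$. Locally uniformly, their coefficient tends to $\theta^*$. By (W1) and (W2), their initial values are bounded below and become locally constant. By (P4), every limit is a spatially constant solution of $U'=\theta^*U^p$. Therefore
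\[
z(x,t)=z(x,t_n)-\theta^*(t-t_n)+o(h_n).
\]
We have $|a_n-a|=o(R_n)$ and $E_n\to0$. So (W2) and \eqref{asym} give
\[
z(x,t)=\theta^*\Big(T-t+\frac{|x-a|^2}{4m|\ln h_n|}\Big)+o(h_n).
\]
By \eqref{cyl} the error is $o(z)$. Finally $h_{n+1}\le T-t+|x-a|^2\le Ch_n/b_n$, so $|\ln h_n|\sim|\ln(T-t+|x-a|^2)|$. Returning to $\Omega$ and to $u=(\la z)^{-1/\la}$, we obtain \eqref{profile}. This proves $(iv)$ and completes the proof of Proposition \ref{prop-core}. \qed

\section{Appendix: proof of Lemma \ref{lem-gauss}}

The covariance of $\Gamma_\ell$ is $(8\pi\ell^2)^{N/2}$ times the Neumann heat kernel at time $2\ell^2$. Use the variables $y=x/\ell$. By (P4), near any base point the covariance equals
\[
e^{-|y-y'|^2/8}+e^{-|y-\bar y'|^2/8}+o(1)
\]
locally, with all derivatives, and uniformly in the base point. Here $\bar y'$ is the reflection of $y'$ in the tangent plane at a boundary point nearest to the base point. Thus
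\begin{equation}\label{var}
\operatorname{Var}\Gamma_\ell=1+e^{-\mathsf d^2/2}+o(1).
\end{equation}
For a unit vector $e$, the limiting covariance of $\Gamma_\ell$ and $\ell^2\partial_e^2\Gamma_\ell$ at one point tends to $-\frac14$ as $\mathsf d\to\infty$, and to $-\frac12$ as $\mathsf d\to0$.

By (P1) and local regularity, all scaled derivatives of $\Gamma_\ell$ have bounded variances, uniformly in $\ell\le1$. By the Sobolev inequality, the scaled $C^3$ norm on a ball of radius $\ell$ has bounded expectation. The Borell--TIS inequality \cite{AT07} says that a bounded centered Gaussian field $Y$ with variances at most $\varsigma^2$ satisfies $\mathbb P(\sup Y>\mathbb E\sup Y+\sigma)\le e^{-\sigma^2/2\varsigma^2}$. A union bound over $O(\ell^{-N})$ balls gives $(i)$.

The same argument gives the following bound for
\[
Y(x,e)=\Gamma_\ell(x)+\vartheta\ell^2\partial_e^2\Gamma_\ell(x),\qquad0\le\vartheta\le1 .
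\]
If $\operatorname{Var}Y\le\varsigma^2+o(1)$ on a set covered by $O(\ell^{-n})$ balls of radius $\ell$, then on that set, with probability tending to one,
\begin{equation}\label{union}
\sup_{x,e}Y\le\big(\varsigma\sqrt{2n}+o(1)\big)\sqrt{|\ln\ell|}.
\end{equation}
We may always take $n=N$, and we may take $n=N-1$ on a layer $\{\mathsf d\le R\}$.

Take $\vartheta=0$, use \eqref{var} on $\{\mathsf d\le R\}$ and on $\{\mathsf d\ge R\}$, and let $R\to\infty$. This gives $\max\Gamma_\ell\le(1+o(1))\Lambda_\ell$. If $N\ge3$, then $N_*=2N-2>N$. So for large $R$ the bound \eqref{union} is at most $(1-2c')\Lambda_\ell$ on both $\{c\le\mathsf d\le R\}$ and $\{\mathsf d\ge R\}$, for some $c'>0$. If $N=1$, it is $o(\Lambda_\ell)$ on $\{\mathsf d\le c\}$. This proves $(iv)$.

For the lower bound, choose about $(R\ell)^{-N}$ points in a fixed interior ball, or about $(R\ell)^{1-N}$ points of $\partial\Omega$, at mutual distances at least $R\ell$. The variances tend to $1$ in the first case and to $2$ in the second. By (P1), the correlations are at most $\kappa=Ce^{-R^2/C}$. We compare with equally correlated variables by Slepian's inequality \cite{AT07}. It shows that the maximum of $n$ standard Gaussian variables with correlations at most $\kappa$ exceeds $(1-o(1))\sqrt{2(1-\kappa)\ln n}$ with probability tending to one. Letting $R\to\infty$, we get $\max\Gamma_\ell\ge(1-o(1))\Lambda_\ell$. Since $\mathbb E\|\Gamma_\ell\|_{L^2}^2\le C$, this proves $(ii)$.

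Finally, fix $\vartheta>0$ small and then $R$ large. By the covariances computed above, for small $\ell$,
\[
\operatorname{Var}Y\le1-\vartheta/4\ \text{ on }\{\mathsf d\ge R\},\qquad\operatorname{Var}Y\le2-\vartheta/4\ \text{ on }\{\mathsf d\le1/R\}.
\]
By \eqref{union}, there is $c>0$ such that $Y\le(1-c)\Lambda_\ell$ on these two sets, and $\Gamma_\ell\le(1-c)\Lambda_\ell$ on $\{1/R\le\mathsf d\le R\}$, with probability tending to one. Wherever $\Gamma_\ell\ge(1-c/2)\Lambda_\ell$, we then have $\vartheta\ell^2\partial_e^2\Gamma_\ell\le-c\Lambda_\ell/2$ for every $e$. This is $(iii)$. \qed

\section{Parabolic estimates with Neumann condition}\label{sec-par}

We list the standard facts used above; see \cite{Dav89,LSU68,Lun95}. Let $G=R(\Omega-a)$ with $a\in\bar\Omega$ and $R\ge1$. These domains have uniformly smooth boundary charts, and any two points are joined in $\bar G$ by a path of length comparable to their distance. So the constants below, and those in Taylor's formula and in the interpolation inequalities, do not depend on $a$ or $R$.

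\smallskip
(P1) For $t\le2$, the Neumann heat kernel of $G$ is positive and at most $Ct^{-N/2}e^{-|y-y'|^2/(Ct)}$. This follows by scaling from the bound on $\Omega$. Solutions with a source and a prescribed flux are given by the volume and surface potentials of this kernel.

\smallskip
(P2) Let $0\le\alpha\le\alpha'<3$ with $\alpha,\alpha'\notin\{1,2\}$, and let $C^\alpha$ be the H\"older space of order $\alpha$. Assume that $\partial_\nu f=0$ if $\alpha>1$. Then for all $t>0$,
\[
\|e^{t\Delta}f\|_{C^{\alpha'}(\bar G)}\le C\big(1+t^{-\frac{\alpha'-\alpha}2}\big)\|f\|_{C^\alpha(\bar G)},\qquad\|\nabla e^{t\Delta}f\|_{L^\infty}\le Ct^{-1/2}\|f\|_{L^\infty}.
\]
The first bound follows from local Schauder theory for $t\le1$, and then from the maximum principle. The second is scale invariant and holds on $\Omega$.

\smallskip
(P3) Let $\partial_tw-\Delta w=Vw+f$ in $(G\cap B(0,3))\times[0,\frac12]$, with $\partial_\nu w=g$ on $\partial G\cap B(0,3)$ and $\sup_t\|V\|_{C^{3/4}}\le1$. Then
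\[
\|w(\tfrac12)\|_{C^{2,1/2}(G\cap B(0,2))}\le C\sup_t\big(\|w\|_{L^\infty}+\|f\|_{C^{3/4}}+\|g\|_{C^4}+\|\partial_tg\|_{C^4}\big),
\]
where all norms are in the space variable. To see this, remove $g$ by subtracting an extension, and bound $w$ in $C^{1,3/4}$ on a smaller cylinder by local Sobolev estimates. Then multiply by a cutoff satisfying the Neumann condition, and use Duhamel's formula with (P2) for $\alpha=\frac34$, $\alpha'=\frac52$.

\smallskip
(P4) For $x\in\bar G$ and $0<R'\le R$ there is a smooth $\chi:\bar G\to[0,1]$, supported in $B(x,R')$, with $\chi(x)=1$, $\partial_\nu\chi=0$ and $|\nabla^i\chi|\le CR'^{-i}$ for $i=1,2$. Near the boundary one takes a product in normal coordinates.

As $R\to\infty$, the domains $G$ converge locally smoothly, along subsequences, to $\R^N$ or to a half-space. Uniformly bounded Neumann solutions on growing balls, with bounded right sides and locally uniformly convergent data, converge along subsequences to a bounded solution on the limit domain. Bounded solutions there are determined by their data. In the same way, by (P1) and local regularity, the heat kernels converge locally smoothly for $t>0$ to the Neumann kernel of the limit domain.

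\end{document}
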